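\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\bgeo}{\beta_{\mathrm{geo}}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
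\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Arithmetic manifolds and Lichtenbaum's conjecture]{Arithmetic manifolds, $K_3$,\\ and Lichtenbaum's conjecture at $-1$\\ for arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lichtenbaum's conjecture on the leading term of the Dedekind zeta function at $-1$, in its usual form with an unspecified power of $2$, for every number field. It follows that, for a field $F$ with $r$ complex places, the normalised fundamental class of an arithmetic quotient of $(\Hy^3)^r$ generates a subgroup of index $|K_2(\OO_F)|$ in $\bigwedge^rK_3(F)_\tf$, up to a power of $2$. This extends the index formula of Burns, de Jeu, Gangl, Rahm and Yasaki from imaginary quadratic fields to all number fields.
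\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The general context}
Let $F$ be a number field with ring of integers $\OO_F$ and $r$ complex places. The group $K_2(\OO_F)$ is finite and $K_3(F)$ is finitely generated of rank $r$. By Borel \cite{Bo77}, the leading coefficient $\zeta_F^*(-1)$ of the zeta function at $-1$ is a rational multiple of the covolume $R_2(F)$ of $K_3(F)$ under the Beilinson regulator. Lichtenbaum's conjecture \cite{Li} at $-1$ identifies the multiple: for some integer $n_F$ one should have
\begin{equation}\label{licht}
\zeta_F^*(-1)=\pm2^{n_F}\,\frac{|K_2(\OO_F)|}{|K_3(F)_{\rm tor}|}\,R_2(F).
\end{equation}

For totally real fields this is a theorem of Wiles \cite{Wi}. For abelian fields it is proved in \cite{KNF,HK,BG}, and abelian extensions of imaginary quadratic fields are treated in \cite{JL}. The proofs in positive rank use cyclotomic or elliptic units, for which no substitute is known over a general field. The recent papers \cite[\S3]{Ch} and \cite[\S1]{GGY} record the general case as open.

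The conjecture has a geometric meaning. For an imaginary quadratic field $k$, Burns, de Jeu, Gangl, Rahm and Yasaki \cite[\S4]{BJGRY} use a tessellation of hyperbolic $3$-space to construct an element of $K_3(k)_\tf$. From Humbert's volume formula and the abelian case of \eqref{licht} they deduce that it generates a subgroup of index $|K_2(\OO_k)|$. Relations between $K_2$ and arithmetic hyperbolic $3$-manifolds were studied earlier by Calegari and Venkatesh \cite{CV}.

In this paper we reverse that deduction. We compute the index by means of the homology of arithmetic groups, for an arbitrary number field, and obtain \eqref{licht} as a result.

\subsection{The main results}
In \S\ref{s2} we state the main result, Theorem~\ref{main}: \emph{the formula \eqref{licht} holds for every number field}. Its geometric form is Corollary~\ref{geo}. The theorem covers every odd prime $p$, with no condition on the ramification of $p$ or on the roots of unity in $F$ and its completions. We do not determine the exponent $n_F$, and we do not treat other negative integers.

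In the same section we reduce the theorem to the following statement. If $F$ is totally imaginary and all its $p$-adic completions contain $\mu_p$, then the $p$-adic valuation of the error in \eqref{licht} is a sum of terms that depend only on those completions. These terms never have to be computed, because the known cases force the error to vanish.

In \S\ref{s3} we define a transfer map. It integrates extension classes of local Steinberg modules over an $S$-arithmetic group, and returns such a class at one further place. We show that it commutes with passage to Levi subgroups.

In \S\ref{s4} we apply the transfer for $\SL_2$ to \'etale Chern classes and to classes at auxiliary places. The resulting numbers behave like a Kolyvagin system, and their greatest common divisor measures the error in \eqref{licht}. The algebra here is modelled on Mazur and Rubin \cite{MR}. The auxiliary classes are tame analogues of the extension classes in \cite{Sp}, and the auxiliary places are of the kind used in \cite{Ve}.

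Local roots of unity make these numbers divisible by powers of $p$ that no choice of auxiliary places can remove. We overcome this in \S\ref{s5}. There the transfer for a second number field produces classes on $p$-adic groups that are rationally proportional to products of Chern classes, and that can be controlled modulo $p$.

Finally, in \S\ref{s6} we show that a suitable integral of these classes is a unit. We first prove non-vanishing for $\GL_d$, where $d=[F(\mu_p):F]$, by localising at an element of order $p$. This use of torsion goes back to Brown's work on Euler characteristics (see \cite[Chap.~IX]{Br}). We then pass to the Levi subgroup $\GL_2\times\GL_{d-2}$, a step suggested by the Harder--Narasimhan recursion \cite{HN} over function fields. Appendix~\ref{app} proves a lemma on $p$-adic Lie groups.

\subsection{Notations and conventions}
We fix an odd prime $p$, with valuation $\ord$. For a finite place $u$ we write $k_u$ for the residue field and $q_u$ for its order. We set $w_j(F)=|H^0(F,\Q/\Z(j))|$. The subscript `tf' denotes the quotient by torsion. The symbol $\doteq$ means equality up to a unit of the coefficient ring.

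Modules over a locally profinite group $J$ are smooth, and $D(J)$ is their derived category. An element of $\Ext^i_J(A,B)$ is regarded as a morphism $A\to B[i]$. We write $\Ind$ and $\ind$ for unnormalised smooth and compact induction, and $\cS(Z)$ for the locally constant functions of compact support on $Z$. For a discrete group $\Lambda$, the complex $\cC(\Lambda,A)$ is the standard one computing $H_*(\Lambda,A)$.

For a group $C$ of order $p$, a morphism of bounded complexes of $\Fp[C]$-modules is a \emph{stable equivalence} if it is an isomorphism on Tate cohomology. Tensor products of stable equivalences are stable equivalences.

\section{The conjecture of Lichtenbaum and a geometric element}\label{s2}

\subsection{Statement of the main result}

\subsubsection{}\label{facts}
We first recall some facts; see \cite[Chap.~VI]{We} for the $K$-theory. Let $\Sigma$ be a finite set of finite places containing those above $p$. By Tate, and by Levine \cite{Le} and Merkurjev--Suslin \cite{MS}, Chern classes give isomorphisms
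\begin{align*}
K_2(\OO_{F,\Sigma})\otimes\Z_p&\cong H^2(\OO_{F,\Sigma},\Z_p(2)),\\
K_3(F)\otimes\Z_p&\cong H^1(\OO_{F,\Sigma},\Z_p(2))\cong\Z_p^r\oplus\Z_p/w_2(F).
\end{align*}
The classes in $H^2$ that are locally trivial at $\Sigma$ form the $p$-part of the wild kernel $WK_2(F)$. Moore's reciprocity sequence gives
\begin{equation}\label{moore}
\ord|K_2(\OO_F)|=\ord|WK_2(F)|-\ord w_1(F)+\sum_{u\mid p}\ord|\mu(F_u)|.
\end{equation}

The Hurewicz map $K_3(F)\to H_3(\SL(F),\Z)$ is bijective after inverting $2$. So a basis $y_1,\dots,y_r$ of $\Hom(K_3(F),\Z)$ defines classes in $H^3(\SL(F),\Q)$. On $H_3(\SL_2(\CC),\Z)$ the Beilinson regulator is $\pm i$ times hyperbolic volume \cite[\S4]{Ha}. As in \cite{BJGRY}, we normalise $R_2(F)$ by the lattice $2\pi i\Z$ at each complex place. Hence, up to sign and a power of $2$, the class of the volume form of $(\Hy^3)^r$ is
\begin{equation}\label{volclass}
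\vol=\pi^rR_2(F)\,y_1\cup\dots\cup y_r.
\end{equation}

Let $B$ be a quaternion algebra over $F$ that ramifies at all real places, and let $\Gamma_B$ be the group of elements of norm one in a maximal order. Then \eqref{volclass} also holds on $\Gamma_B\subset\SL_4(F)$. Borel's volume formula \cite{Bo81} and the functional equation give, up to a power of $2$,
\begin{equation}\label{borelvol}
\vol\bigl(\Gamma_B\backslash(\Hy^3)^r\bigr)=\pi^r\,|\zeta_F^*(-1)|\prod_{u}(q_u-1),
\end{equation}
where $u$ runs over the finite places that ramify in $B$.

\subsubsection{}
Our main result is the following.

\begin{theorem}\label{main}
The formula \eqref{licht} holds for every number field $F$.
\end{theorem}

Take $B$ to be a division algebra, and let $\Gamma\subset\Gamma_B$ be torsion-free of finite index. Then $M=\Gamma\backslash(\Hy^3)^r$ is a closed oriented manifold. Define $\beta_\Gamma$ in $\Q\otimes\bigwedge^rK_3(F)_\tf$ by requiring that $y_1\wedge\dots\wedge y_r$ take the value $\langle y_1\cup\dots\cup y_r,[M]\rangle$ on it. With the product as in \eqref{borelvol}, put
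\[
\bgeo=\frac{w_2(F)}{[\Gamma_B:\Gamma]\prod_u(q_u-1)}\,\beta_\Gamma .
\]
By \eqref{volclass} and \eqref{borelvol}, this is $w_2(F)\zeta_F^*(-1)/R_2(F)$ times a generator of $\bigwedge^rK_3(F)_\tf$, up to a power of $2$. For imaginary quadratic $F$ it therefore agrees with the element of \cite[\S4]{BJGRY} up to sign and a power of $2$. Theorem~\ref{main} is equivalent to the following statement.

\begin{corollary}\label{geo}
For every number field $F$ one has
\[
\Z[\tfrac12]\cdot\bgeo=|K_2(\OO_F)|\cdot\Z[\tfrac12]\otimes{\textstyle\bigwedge^r}K_3(F)_\tf .
\]
\end{corollary}

\subsection{The proof of Theorem \ref{main}: reduction to a local statement}
We must prove the vanishing of
\[
f(F)=\ord\frac{w_2(F)\,\zeta_F^*(-1)}{|K_2(\OO_F)|\,R_2(F)} .
\]
Call $F$ \emph{special} if it is totally imaginary and $\mu_p\subset F_u$ for all $u\mid p$. Sections \ref{s3}--\ref{s6} are devoted to the next result.

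\begin{theorem}\label{local}
There is a function $c$, on isomorphism classes of finite extensions of $\Q_p$ containing $\mu_p$, such that $f(F)=\sum_{u\mid p}c(F_u)$ for all special $F$.
\end{theorem}

Write $\rho_F$ for the permutation character of $G_\Q$ attached to $F$.

\begin{lemma}\label{artin}
The rule $\rho_F\mapsto f(F)$ extends to a linear form on the $\Q$-span of the $\rho_F$.
\end{lemma}

\begin{proof}
This is a case of Artin formalism \cite{Bu}; we recall the argument. Let $E/\Q$ be Galois with group $G$, and let $n$ be divisible by $p$ and by the discriminant of $E$. The complex $R\Gamma_c(\OO_E[1/n],\Z_p(-1))$ is perfect over $\Z_p[G]$. Over $\CC_p\cong\CC$ the regulator identifies its even and odd cohomology equivariantly. Projective $\Z_p[G]$-modules are determined by their characters, so the resulting Euler characteristic comes from an element $(x_\chi)$ of $K_1(\CC_p[G])=\prod_\chi\CC_p^\times$.

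Taking invariants under $H\subset G$ gives the complex for $F=E^H$. By duality, $\prod_\chi x_\chi^{\dim\chi^H}$ is $R_2(F)|K_2(\OO_F[1/n])|/w_2(F)$ up to a $p$-adic unit. The number $\zeta_F^*(-1)\prod_{u\mid n}(1-q_u)$ is a product of the same shape, and $K_2(\OO_F)$ has index $\prod_{u\mid n}(q_u-1)$ in $K_2(\OO_F[1/n])$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{local}]
We first show that $c$ respects linear relations among permutation characters of $G_{\Q_p}$. Let $\Omega/\Q_p$ be Galois with group $H$. By a theorem of Moret-Bailly (see \cite[Prop.~3.2]{Ca}), there is an $H$-extension $E/E_0$ of number fields such that $p$ splits completely in $E_0$ and all completions above $p$ give the $H$-extension $\Omega/\Q_p$. Composing with a suitable quadratic field, we can make $E_0$ totally imaginary. If $H'\subset H$ fixes $\mu_p\subset\Omega$, then $E^{H'}$ is special and $f(E^{H'})=[E_0:\Q]\,c(\Omega^{H'})$. Now apply Lemma~\ref{artin}.

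Given $F$, use Krasner's lemma to choose a totally real field $F^+$ with $F^+\otimes\Q_p\cong F\otimes\Q_p$. Let $k$ be an imaginary quadratic field in which $p$ splits. Then
\[
\phi=\rho_F-\rho_{F^+}+r(2\rho_\Q-\rho_k)
\]
vanishes on all decomposition groups at $p$ and $\infty$. Moreover $f$ vanishes on $F^+$ and $\Q$ by \cite{Wi}, and on $k$ by \cite{KNF,HK,BG}. So it suffices to show that $f(\phi)=0$.

Let $\Xi\subset G_\Q$ be the compact set consisting of the complex conjugations, and of the elements of decomposition groups at $p$ that act non-trivially on $\mu_p$. Decomposition groups of distinct places of $\overline\Q$ meet trivially \cite[Cor.~12.1.3]{NSW}. So an element that commutes with an element of $\Xi$ lies in a decomposition group at $p$ or $\infty$. Thus the compact set $\{g^j:\phi(g)\ne0,\ j\in\widehat\Z\}$ misses $\Xi$, and this remains true in a sufficiently large finite quotient of $G_\Q$.

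In that quotient, Artin induction writes $\phi$ as a rational combination of permutation characters attached to subgroups of the groups $\langle g\rangle$ with $\phi(g)\neq0$. Their fixed fields are special. Hence $\phi=\sum a_i\rho_{F_i}$ with $F_i$ special, and $f(\phi)=\sum_ia_i\sum_{u\mid p}c(F_{i,u})$. This is zero by the first paragraph, because $\phi$ restricts to zero on $G_{\Q_p}$.
\end{proof}

\section{Steinberg modules, measures, and a transfer map}\label{s3}

From now on $F$ is special. Unless stated otherwise, coefficients are in $R=\Z/p^m$.

\subsection{Measures}
For a group $Z$ over $F_u$ with $u\nmid p$, we put $n_Z=0$ and let $\mu_Z\colon\cS(Z)\to R$ be a Haar measure that gives small compact open subgroups invertible volume. For $u\mid p$ we put $n_Z=\dim_{\Q_p}Z$, and use a class of degree $n_Z$ instead.

\begin{lemma}\label{measure}
Let a $p$-adic Lie group $J$ act transitively on a $p$-adic manifold $Z$, and let $z\in Z$. Assume either that $J_z$ is perfect, or that $R=\Fp$ and the determinants of $J_z$ on the tangent space lie in $p^\Z(1+p\Z_p)$.
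\begin{itemize}
\item[(i)] The module $\Ext_J^{n_Z}(\cS(Z),R)$ is free of rank one. We call a generator $\mu_Z$ a \emph{measure}. For small compact open $H\subset J$, the class $\mu_Z(1_{Hz})\in H^{n_Z}(H,R)$ is Poincar\'e dual to a fundamental class of $H_z$.
\item[(ii)] Let $R=\Fp$. The pullback of a measure along $J'\to J$, restricted to an open orbit of $J'$, is a measure. If $J$ is transitive on $Z_1\times Z_2$, then $\mu_{Z_1}\otimes\mu_{Z_2}$ is a measure.
\item[(iii)] Let $R=\Fp$, let $Z$ be an $F_u$-vector space, and let $J=Z\rtimes C$, where $C$ has order $p$ and acts linearly without non-zero fixed vectors. Then $\mu_Z$ is a stable equivalence for $C$. This also holds for $u\nmid p$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app}. Norms from $\Q_p(\mu_p)$ lie in $p^\Z(1+p\Z_p)$. So for $R=\Fp$ the hypothesis holds for all algebraic actions over $F_u$.

\subsection{The transfer}

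\subsubsection{}\label{steinberg}
Let $G$ be a product of groups $\GL_N$ and $\SL_2$, and write $G_u=G(F_u)$. The Steinberg module $\St_u$ is the module of locally constant functions on the flag variety over $F_u$, modulo those pulled back from smaller flag varieties. The module $\St_F$ consists of the finite combinations of $F$-rational flags that push forward to zero on every smaller flag variety. Evaluation gives a $G(F)$-invariant pairing $\langle\ ,\ \rangle\colon\St_u\otimes\St_F\to R$.

Let $P=MU$ be a parabolic subgroup, with opposite $\bar P=M\bar U$. There are adjoint maps
\[
\Ind_{P_u}^{G_u}\St_{M,u}\twoheadrightarrow\St_u,\qquad \St_F\hookrightarrow\ind_{P(F)}^{G(F)}\St_{M,F}.
\]
On functions supported in $P_u\bar U_u$, the first is an isomorphism of $\bar P_u$-modules $\cS(\bar U_u)\otimes\St_{M,u}\cong\St_u$; see \cite[\S3]{BS}.

Let $S$ be a finite set of finite places. Put $\St_S=\bigotimes_{u\in S}\St_u$ and $\cD=\St_F\otimes\St_S$. By Borel and Serre \cite[\S6]{BS}, an $S$-arithmetic group $\Gamma\subset G(F)$ without $p$-torsion is a duality group over $R$ with dualising module $\cD$. That is, a fundamental class in $H_\nu(\Gamma,\cD)$ induces
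\[
H^i(\Gamma,A)\cong H_{\nu-i}(\Gamma,\cD\otimes A),\qquad\Ext^i_\Gamma(\cD,A)\cong H_{\nu-i}(\Gamma,A).
\]
Here $\nu=rN^2-N+N|S|$ for $\GL_N$, and $\nu=3r-1+|S|$ for $\SL_2$.

\subsubsection{}
Fix a finite place $h\notin S$ and put $\Lambda=G(\OO_{F,S\cup\{h\}})$. Let $\Lambda$ and $G_h$ act on $\cS(G_h)$ by left and right translation respectively. Write $\cS(G_h)=\varinjlim R[G_h/H]$ and apply duality to the stabilisers in $\Lambda$. We find that $H_i(\Lambda,\cS(G_h)\otimes\cD)$ vanishes for $i>\nu$, and for $i=\nu$ is the module of smooth functions on $\Lambda\backslash G_h$. The constant function $1$ therefore defines a morphism in $D(G_h)$,
\[
[\Lambda]\colon R[\nu]\to\cC(\Lambda,\cS(G_h)\otimes\cD).
\]

\begin{definition}\label{transfer}
The \emph{transfer} of $\theta\in\Ext^j_\Lambda(\St_S,R)$ is the class $\Theta(\theta)$ in $\Ext_{G_h}^{j-\nu+n_{G_h}}(\St_h,R)$ given by the composite
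\begin{multline*}
\St_h[\nu]\xrightarrow{[\Lambda]}\cC(\Lambda,\St_h\otimes\cS(G_h)\otimes\cD)\longrightarrow\cC(\Lambda,\cS(G_h)\otimes\St_S)\\
\xrightarrow{\mu_{G_h}\otimes\theta}\cC(\Lambda,R)[j+n_{G_h}]\longrightarrow R[j+n_{G_h}].
\end{multline*}
The second arrow sends $x\otimes\varphi\otimes y$, with $x\in\St_h$ and $y\in\St_F$, to the function $g\mapsto\varphi(g)\langle gx,y\rangle$. The measure is taken for the action of $G_h\times G_h$, and the last arrow is the augmentation.

If $\psi$ is a smooth character of $G_h$ that is trivial on $\Lambda$, then using $\psi\mu_{G_h}$ gives a class $\Theta^\psi(\theta)$ in $\Ext_{G_h}^*(\St_h,\psi^{-1})$.
\end{definition}

Up to units, the transfer commutes with products of groups and with reduction of coefficients. For $h\nmid p$ it is also defined over $\Z_{(p)}$, $\Z_p$ and $\RR$. It satisfies the projection formula
\begin{equation}\label{projection}
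\Theta(\alpha|_\Lambda\cup\theta)=\pm\,\alpha\cup\Theta(\theta)\qquad(\alpha\in H^*(G_h,R)).
\end{equation}
Indeed, $\cS(G_h)$ is compactly induced from the diagonal of $G_h\times G_h$, on which $\alpha\otimes1$ and $1\otimes\alpha$ agree.

\subsection{Passage to Levi subgroups}\label{levisec}
In this subsection $R=\Fp$.

\begin{definition}
Suppose that $\mu_p\subset F_u$. A \emph{multiplicative family} at $u$ consists of classes $\theta_N\in\Ext^*_{\GL_N(F_u)}(\St_u,\Fp)$, for $1\le N<p$, such that
\[
\theta_{a+b}|_{P_u}\doteq\mu_{U_u}\otimes\theta_a\otimes\theta_b\quad\text{on}\quad\St_u\cong\cS(U_u)\otimes\St_{M,u}
\]
for every maximal parabolic $P=MU$ with $M=\GL_a\times\GL_b$.
\end{definition}

Assume that $S\cup\{h\}$ contains the places above $p$, that $\mu_p\subset F_u$ for $u\in S$, and that $\OO_{F,S\cup\{h\}}$ is a principal ideal domain. Let $\kappa\colon F_h^\times\to\Fp^\times$ be $|\cdot|_h$ if $h\nmid p$, and trivial otherwise. The reciprocity law for $F(\mu_p)/F$ shows that $\kappa$ is trivial on $\OO^\times_{F,S\cup\{h\}}$. Given a multiplicative family $(\theta_{u,N})$ at each $u\in S$, write $\Theta_N^\psi=\Theta^\psi(\bigotimes_u\theta_{u,N})$, omitting $\psi$ if it is trivial.

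\begin{proposition}\label{levi}
Let $P=MU$ be the upper block triangular subgroup of $\GL_N$ of type $(a,b)$. Suppose that $\kappa^N=1$, and put $\psi=\kappa^{-a}\circ\det$. Then
\[
\Theta_N^\psi|_{\bar P_h}\doteq\mu_{\bar U_h}\otimes\Theta_a\otimes\Theta_b .
\]
In particular, if $\kappa=1$ then $(\Theta_N)$ is a multiplicative family at $h$.
\end{proposition}

\begin{proof}
Write $\Lambda_P=\Lambda_M\Lambda_U$ for $\Lambda\cap P$, and $U_S=\prod_{u\in S}U_u$. Note that $\nu=\nu_M+2rab$.

We first treat $U$. The quotient of $U(F\otimes\RR)\times U_S\times U_h$ by $\Lambda_U$ is a compact connected abelian group with $p$-divisible dual. So it has the mod $p$ cohomology of a point, and therefore
\begin{equation}\label{solenoid}
\cC(\Lambda_U,\cS(U_S\times U_h))\simeq\Fp[2rab].
\end{equation}
A generator is the product of the indicator function of a small compact open subgroup $H$ with the fundamental class of $\Lambda_U\cap H\cong\Z^{2rab}$. This lattice has the same mod $p$ cohomology as $H$. By Lemma~\ref{measure}(i), the isomorphism \eqref{solenoid} is thus given, up to a unit, by $\mu_{U_S}\otimes\mu_{U_h}$ followed by the augmentation.

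Next we compute the image of $[\Lambda]$ under $\St_F\hookrightarrow\ind\St_{M,F}$. The group $\Lambda$ is transitive on $G(F)/P(F)$, and $\St_S\cong\cS(U_S)\otimes\St_{M,S}$. By Shapiro's lemma and \eqref{solenoid}, the target is
\[
\cC(\Lambda_P,\cS(G_h)\otimes\cS(U_S)\otimes\cD_M)\simeq\cC(\Lambda_M,\cS(U_h\backslash G_h)\otimes\cD_M)[2rab].
\]
Its top homology lies in degree $\nu$ and consists of the smooth functions on $\Lambda_MU_h\backslash G_h$. The image of $[\Lambda]$ is $G_h$-invariant, hence constant. It is non-zero, because $H_\nu$ is left exact for groups of homological dimension $\nu$.

Now evaluate the transfer on $\cS(\bar U_h)\otimes\St_{M,h}\subset\Ind\St_{M,h}$. By adjointness, the second arrow of Definition~\ref{transfer} factors through $\ind\St_{M,F}$. For $y\in\St_{M,F}$ it sends $x\otimes\varphi\otimes y$ to $g\mapsto\varphi(g)\langle x(g),y\rangle$. This function is supported on the big cell $U_hM_h\bar U_h$, and the multiplier $\langle x(g),y\rangle$ is left $U_h$-invariant. So, after applying \eqref{solenoid}, the first two arrows of Definition~\ref{transfer} are obtained from the morphism
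\[
\cS(\bar U_h)[\nu_M]\to\cC(\Lambda_M,\cS(M_h\times\bar U_h)\otimes\cD_M)
\]
given by multiplication with the constant function, by tensoring with $\St_{M,h}$ and pairing. This morphism is $\mathrm{id}\otimes[\Lambda_M]$ up to a unit, since a morphism from a module placed in the top homological degree is determined by its effect on homology.

Finally, on the big cell we have
\[
\psi\mu_{G_h}\doteq\mu_{U_h}\otimes\mu_{M_h}\otimes\mu_{\bar U_h},
\]
equivariantly for $\Lambda_P\times\bar P_h$. For $h\mid p$ this is Lemma~\ref{measure}(ii). For $h\nmid p$, Haar measure on the big cell is $\delta^{-1}$ times the product measure, where $\delta(m_1,m_2)=\kappa(\det m_1)^b\kappa(\det m_2)^{-a}$, and $\delta=\psi|_{M_h}$. By hypothesis, $\bigotimes\theta_{u,N}$ restricts to $\mu_{U_S}$ tensored with the classes for $M$. The factors $\mu_{U_S}\otimes\mu_{U_h}$ give \eqref{solenoid}. What remains is $\mu_{\bar U_h}$ tensored with the transfer for $M$.
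\end{proof}

\subsection{The group $\SL_2$}

\subsubsection{}\label{tree}
The finitely supported cochains on the tree of $\SL_2(F_u)$ give a resolution
\[
0\to R[\text{vertices}]\to R[\text{edges}]\to\St_u\to0 .
\]
There are two orbits of vertices, which we call even and odd. With $I$ an Iwahori subgroup, we obtain an exact sequence
\begin{equation}\label{treeseq}
R\xrightarrow{(q_u+1)(1,-1)}R^2\longrightarrow\Ext^1_{\SL_2(F_u)}(\St_u,R)\longrightarrow H^1(I,R).
\end{equation}
Let $z_u$ be the image of $(1,0)$. Let $s_u$ be the class of $0\to R\to\cS(\PP^1(F_u))\to\St_u\to0$. Orient the edges from even to odd, and lift each to the indicator function of the ends towards which it points. This shows that $\pm s_u$ is the image of $(1,-q_u)$.

For $u\notin S\cup\{h\}$, the transfers for $S\cup\{u\}$ and for $S$ are related by
\begin{equation}\label{addplace}
\Theta(z_u\otimes\theta)\doteq\Theta(\theta),
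\end{equation}
with a unit independent of $\theta$. Here $\theta$ is a class on $\St_S$ for the larger group, and is restricted on the right. Indeed, $z_u$ is the connecting map of the resolution followed by summation over even vertices. The connecting map takes the fundamental class to the fundamental classes of the vertex stabilisers. By strong approximation the even vertices form one orbit, with stabiliser $\SL_2(\OO_{F,S\cup\{h\}})$.

\subsubsection{}
Let $G'=\SL_2\times\GL_1\to\GL_2$ be the product map. On local and on $S$-integral points its kernel and cokernel are finite $2$-groups, so pullback on $\Ext$-groups is injective. If a class $\theta$ for $\GL_2$ pulls back to $\theta'\otimes\theta_1$, then
\begin{equation}\label{isogeny}
\Theta_{\GL_2}(\theta)|_{G_h'}\doteq\Bigl(\sum_xx^*\Theta_{\SL_2}(\theta')\Bigr)\otimes\Theta_{\GL_1}(\theta_1).
\end{equation}
Here $x$ runs over the finite set $\Lambda\backslash G_h/G'_h$ and acts by conjugation. To see this, split $\cS(G_h)$ according to these double cosets. The trivial coset contributes the transfer for $G'$, up to a power of $2$, and the others contribute its conjugates.

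\subsection{Classes at auxiliary places}\label{tamesec}
Let $u\nmid p$. Let $A$ be an admissible $R$-free $M_u$-module, $\psi$ a character of $G_u$, and $\delta_P$ the modulus character of $M_u$ on $U_u$. Passage to contragredients and Frobenius reciprocity \cite[Chap.~I]{Vi} give an isomorphism
\begin{equation}\label{frob}
\Ext^*_{M_u}(A,\psi\delta_P)\xrightarrow{\ \sim\ }\Ext^*_{G_u}(\Ind_{P_u}^{G_u}A,\psi),\qquad\alpha\mapsto\textstyle\int_{P\backslash G}\circ\Ind(\alpha).
\end{equation}
The restriction of this class to $\cS(\bar U_u)\otimes A$ is $\mu_{\bar U_u}\otimes\alpha$. It determines $\alpha$, as one sees by taking $\bar U_u$-coinvariants.

Suppose now that $q_u\equiv1\bmod p^m$. The module $X_u=\Hom(F_u^\times,R)$ has a basis consisting of the valuation $o_u$ and a character $\ell_u$ that is surjective on units. View $\lambda\in X_u$ as a class in $H^1$ of the diagonal torus of $\SL_2(F_u)$. Then \eqref{frob} gives a class on $\cS(\PP^1(F_u))=R\oplus\St_u$. It vanishes on $R$, as $\SL_2(F_u)$ is perfect. We denote it by
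\[
\vartheta_u(\lambda)\in\Ext^1_{\SL_2(F_u)}(\St_u,R).
\]
The class $\vartheta_u(o_u)$ has order $p^m$ and vanishes on compact open subgroups. So \eqref{treeseq} gives
\begin{equation}\label{unram}
\vartheta_u(o_u)\doteq z_u .
\end{equation}

\begin{lemma}\label{tame}
For each $\lambda\in X_u$ there is a multiplicative family $(\theta_{u,N})$ with $\theta_{u,N}$ of degree $N$, such that $\theta_{u,1}=\lambda$ and $\theta_{u,2}|_{G'_u}\doteq\vartheta_u(\lambda)\otimes\lambda$ modulo $p$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be $\lambda$ applied to the $i$-th diagonal entry. Apply \eqref{frob}, for the Borel subgroup $P_0$, to $\lambda_1\cup\dots\cup\lambda_N$. For $N=2$ the restriction of the result to the constant functions is
\[
\textstyle\int\lambda_1\cup\lambda_2=(\lambda\circ\det)\cup\int\lambda_2 .
\]
This vanishes, because $\int\lambda_2\in H^1(\GL_2(F_u),\Fp)$ is a multiple of $\lambda\circ\det$, as one checks on the centre. By induction in stages, the class for general $N$ vanishes on $\Ind_P^G\Fp$ for every $P\supsetneq P_0$.

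Since $q_u\equiv1\bmod p$ and $N<p$, the module $\Ind_{P_0}^G\Fp$ is semisimple (Vign\'eras \cite[App.~B]{CHT}). Hence the class descends uniquely to a class $\theta_{u,N}$ on $\St_u$. Its pullback to $\Ind_P^G\St_M$ corresponds to $\theta_{u,a}\otimes\theta_{u,b}$ under \eqref{frob}, so the family is multiplicative. The last assertion follows by pulling $\lambda_1\cup\lambda_2$ back to the torus of $G'$.
\end{proof}

\section{Chern classes and the error term}\label{s4}

Let $h$ be a finite place that does not split in $F(\mu_{p^\infty})$, and let $\Sigma$ consist of $h$ and the places above $p$. Put $L=F(\mu_p)$ and $p^t=|\mu_{p^\infty}(L)|$, and assume that $m>t$.

Let $\cP$ be the set of $u\notin\Sigma$ with $q_u\equiv1\bmod p^m$. For finite $Q\subset\cP$ we write $\OO_Q=\OO_{F,\Sigma\cup Q}$, and we use the transfer with $S=(\Sigma\cup Q)\setminus\{h\}$. A statement holds for \emph{large} $Q$ if it holds whenever $Q$ contains a suitable finite set. By Chebotarev's theorem and the condition on $h$, both $\OO_Q$ and its integral closure in $L$ are principal ideal domains for large $Q$.

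\subsection{Choosing auxiliary places}\label{choosing}

\subsubsection{}
Let $A$ be either $R(2)$, or $R(1)\otimes\chi$ for a character $\chi$ of $\Gal(L/F)$. Let $A^*$ be its Cartier dual, and set
\[
\cH_Q=H^1(\OO_Q,A),\qquad V_Q=\Hom(p^{m-1}\cH_Q,R).
\]
Local duality maps each $H^1(F_u,A^*)$ to $\Hom(\cH_Q,R)$, and hence to the $\Fp$-space $V_Q$. For $u\in\cP$ we identify $H^1(F_u,A^*)$ with $X_u$ by choosing a generator of $A^*$. The kernel of $o_u$ then consists of the classes that are unramified at $u$.

For $A=R(2)$ there is an integer $m_1$, independent of $m$ and $Q$, with
\begin{equation}\label{free}
\cH_Q\cong R^{\,r+|Q|}\oplus(\text{a group killed by }p^{m_1}).
\end{equation}
Indeed, $\cH_Q\cong K_3(F)/p^m\oplus K_2(\OO_Q)[p^m]$, and $K_2(\OO_Q)$ is an extension of $\bigoplus_{u\in Q}k_u^\times$ by the fixed finite group $K_2(\OO_\emptyset)$. So its $p$-part has at least $|Q|$ cyclic factors of order at least $p^m$, and at most $|Q|$ of order greater than $|K_2(\OO_\emptyset)|$. In this case we assume that $m>m_1$.

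Call a class \emph{cyclotomic} if it is inflated from the cyclic group $\Gal(F(\mu_{p^m})/F)$. The first cohomology of this group with values in $R(j)\otimes\chi$ vanishes if $p\nmid j$, and also if $j=0$ and $\chi\ne1$. So $A$ has no non-zero cyclotomic classes, and $A^*$ has none unless $A^*=R$.

\begin{lemma}\label{cheb}
\mbox{}
\begin{itemize}
\item[(i)] Let $Y\subset\bigoplus_{u\in\Sigma}H^1(F_u,A^*)$ be a free $R$-submodule that contains the localisation of no non-zero cyclotomic class. Suppose that $\dim V_Q=\operatorname{rank}Y+|Q|$ for large $Q$. Then, for large $Q$, there are $\lambda_u\in X_u$ for $u\in Q$ which, together with a basis of $Y$, give a basis of $V_Q$.
\item[(ii)] Let $A=R(2)$. Every $Q$ can be enlarged so that, for each $u\in Q$, the elements $o_u$, $\ell_u$ and suitable $\lambda_w\in X_w$ for $w\in Q\setminus\{u\}$ are independent in $V_Q$.
\end{itemize}
\end{lemma}

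\begin{proof}
In (ii) put $Y=0$. For large $Q$, no non-zero class in $H^1(\OO_Q,A^*)$ is locally trivial at $\Sigma\cup Q$. Indeed, such classes lie in the finite group $H^1(\OO_\emptyset,A^*)$ and are not cyclotomic, so each is detected by some place in $\cP$. By Poitou--Tate duality, $o_w\colon\cH_{Q\cup\{w\}}\to R$ is then surjective for $w\in\cP\setminus Q$. Its kernel is $\cH_Q$. So $V_{Q\cup\{w\}}\to V_Q$ is surjective, and its kernel is the line spanned by $o_w$.

Consider a free submodule $Y'$ of $Y\oplus\bigoplus_{u\in Q}X_u$ such that $Y'/p\to V_Q$ is neither injective nor surjective. We claim that there is $w\in\cP\setminus Q$ such that $\ell_w$ is not in the image of $Y'$ in $V_Q$, while $o_w$ is in the image of $Y'$ in $V_{Q\cup\{w\}}$.

Choose $0\neq x\in p^{m-1}\cH_Q$ killed by $Y'$, and $\eta\in Y'\setminus pY'$ with image zero in $V_Q$. By Poitou--Tate duality, $p^{m-1}\eta$ is the localisation of a non-zero class $\varphi\in H^1(\OO_Q,A^*)$. Neither $x$ nor $\varphi$ is cyclotomic, and a group is not the union of two proper subgroups. So there is $w\in\cP\setminus Q$ at which both are locally non-zero. Then $\ell_w(x)\ne0$, which gives the first assertion. By reciprocity, $p^{m-1}\eta$ acts on $\cH_{Q\cup\{w\}}$ as a non-zero multiple of $o_w$. Thus $\eta$ has non-zero image in the kernel of $V_{Q\cup\{w\}}\to V_Q$, which proves the claim.

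Adjoining $w$ to $Q$ and $\ell_w$ to $Y'$ therefore lowers the dimension of the kernel of $Y'/p\to V_Q$ by one. Iteration proves (i) for one large $Q$. It persists when further places $w$ are added with $\lambda_w=o_w$.

For (ii), note that $\dim V_Q=r+|Q|$ and $r\geq1$. The same iteration lets us assume that some family $(\lambda_u)_{u\in Q}$ is independent. Suppose that, for some $u$, the image of $X_u$ lies in its span. Apply the claim to $Y'=X_u\oplus\bigoplus_{u'\ne u}R\lambda_{u'}$. Then $u$ has the required property with $\lambda_w=\ell_w$, and the new place $w$ has it with the original family. The property persists when places are added, so we can treat each $u$ in turn.
\end{proof}

\begin{remark}\label{simult}
The conclusion of (i) says that a multilinear form on $\prod_{u\in Q}X_u/p$ is non-zero. Any $p$ such forms have a common non-vanishing point, because their product has degree at most $p$ in each variable and $|\PP^1(\Fp)|=p+1$.
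\end{remark}

\subsection{Chern classes}
In the rest of this section $A=R(2)$. Put $\cE_Q=\Hom(\cH_Q,R)$ and $\Lambda=\SL_2(\OO_Q)$. The equivariant \'etale Chern class $c_2$ of the standard representation gives a map $H_3(\Lambda,R)\to\cH_Q$. We write its dual as $e\mapsto[e]\in H^3(\Lambda,R)$.

There is a continuous analogue for a non-archimedean local field $\Omega$. For a profinite set $Z$, the local rings of the ring of continuous functions $Z\to\Omega$ are henselian with residue field $\Omega$. So the \'etale cohomology of this ring is $\cS(Z)\otimes R\Gamma(\Omega,-)$. Apply this to the compact open subsets of the nerve of $\SL_2(\Omega)$. The tautological bundle then has a Chern class
\[
c_2\in H^4\bigl(\SL_2(\Omega)\times\Gal(\overline\Omega/\Omega),R(2)\bigr).
\]
By local duality, each $e\in H^1(\Omega,R(-1))$ gives a class $[e]\in H^3(\SL_2(\Omega),R)$. This is compatible with the global construction and with change of $m$.

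For $\Omega/\Q_p$ of degree $n$, fix a complement $E_\Omega\cong\Z_p^n$ to the torsion in $H^1(\Omega,\Z_p(-1))$. For $\SL_2(\Omega)$, cohomology and $\Ext$ with values in $\Z_p$ will mean the inverse limit over $m$ of the finite groups with values in $R$.

\begin{lemma}\label{chern}
\mbox{}
\begin{itemize}
\item[(i)] If $u\in\cP$ and $\lambda\in X_u$, then $[\lambda]\cup\vartheta_u(\lambda)=0$.
\item[(ii)] For $\Omega/\Q_p$ finite, the map
\[
{\textstyle\bigwedge^j}E_\Omega\to\Ext^{3j+1}_{\SL_2(\Omega)}(\St,\Z_p),\qquad e_1\wedge\dots\wedge e_j\mapsto z\cup[e_1]\cup\dots\cup[e_j],
\]
has finite kernel and cokernel.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On the diagonal torus $c_2=-c_1^2$. The K\"unneth components of $c_1$ are a class $x\in H^2(F_u^\times,R)$ and the Kummer map. So $[\lambda]$ restricts to $\pm2x\cup\lambda$. Under \eqref{frob}, the product in question corresponds to $\pm2x\cup\lambda\cup\lambda=0$.

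(ii) By Lazard \cite{La}, the cohomology of a compact open subgroup is finitely generated, and rationally it is that of the Lie algebra $\mathfrak{sl}_2(\Omega)$ over $\Q_p$. The latter is an exterior algebra on $n$ generators of degree $3$. The action on the tree shows that $\SL_2(\Omega)$ has the same rational cohomology, and that $z\,\cup$ maps it isomorphically onto $\Ext^{*+1}(\St,\Z_p)\otimes\Q$.

It remains to see that $e\mapsto[e]$ is rationally injective on $E_\Omega$. The group $H_3(\SL_2(\Omega),\Z)$ maps onto $K_3(\Omega)^{\rm ind}$ by \cite{HT}. The latter has dense image in $H^1(\Omega,\Z_p(2))$, by \cite{Le,MS} and the finiteness of the torsion in $K_2(\Omega)$ \cite{Me}. This gives the injectivity.
\end{proof}

\subsection{A determinant formula}\label{detsec}

\subsubsection{}
Now take $h=v$ with $v\nmid 2p$. Such places exist by Chebotarev's theorem. The Frobenius at $v$ generates $\Gal(F(\mu_{p^\infty})/F)$, so $\ord(q_v^j-1)=\ord w_j(F)$.

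Put $m_0=m_1+t$ and $\bar R=\Z/p^{m-m_0}$, with $m>m_0$. The group $H^1(I,R)=\Hom(k_v^\times,R)$ maps to zero in $H^1(I,\bar R)$. So, by \eqref{treeseq}, the reduction to $\bar R$ of any $\epsilon\in\Ext^1_{\SL_2(F_v)}(\St_v,R)$ comes from a pair $(a,b)$. We set $\deg\epsilon=a+b\in\bar R$. This is well defined, and invariant under conjugation by $\GL_2(F_v)$.

For $e_i\in\cE_Q$ and $\lambda=(\lambda_u)\in\prod_{u\in Q}X_u$, define
\[
\Phi_Q(e_1,\dots,e_r;\lambda)=\deg\Theta\Bigl([e_1]\cup\dots\cup[e_r]\cup\bigotimes_{u\mid p}z_u\otimes\bigotimes_{u\in Q}\vartheta_u(\lambda_u)\Bigr).
\]
This form is multilinear, and alternating in the $e_i$. It vanishes if $e_1=\lambda_u$ for some $u$, by Lemma~\ref{chern}(i). By \eqref{addplace} and \eqref{unram}, adjoining a place $w$ with $\lambda_w=o_w$ changes it only by a unit.

By \eqref{free}, the module $\bar\cE_Q=\cE_Q/\cE_Q[p^{m_0}]$ is free over $\bar R$ of rank $r+|Q|$, and $\bar\cE_Q/p=V_Q$. The form $\Phi_Q$ depends only on the images of the $e_i$ in $\bar\cE_Q$.

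\subsubsection{}
Extend each $y_i$ of \S\ref{facts} to a morphism $R\Gamma(\OO_\emptyset,\Z_p(2))\to\Z_p[-1]$, and let $e_i^0\in\cE_\emptyset$ be its reduction.

\begin{lemma}\label{base}
The number $w_1(F)w_2(F)\zeta_F^*(-1)/R_2(F)$ is $p$-integral, and its image in $\bar R$ is a unit multiple of $\Phi_\emptyset(e_1^0,\dots,e_r^0)$.
\end{lemma}

\begin{proof}
By \eqref{addplace} we may use the transfer with $S=\emptyset$, for $\Lambda=\SL_2(\OO_{F,\{v\}})$. The class $[e_i^0]$ lifts to a class in $H^3(\Lambda,\Z_p)$ that is rationally equal to $\pm y_i$. Over torsion-free rings $H^1(I,-)$ vanishes, so $\deg$ is defined there too. It thus suffices to compute $\deg\Theta(y_1\cup\dots\cup y_r)$. By \eqref{volclass}, we can do so by computing $\Theta(\vol)$ over $\RR$.

At each cusp in $\PP^1(F)$ the volume form has a primitive that is invariant under the stabiliser of the cusp. At $\infty$ it is, up to a constant, the contraction with $t_1\partial/\partial t_1$, where $t_1$ is the height in the first factor $\Hy^3$. These primitives lift $\vol$ to a relative class
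\[
\widetilde{\vol}\in H^{3r}(\Lambda,\PP^1(F);\RR)=\Ext^{3r-1}_\Lambda(\St_F,\RR).
\]
Its value on the fundamental class of a torsion-free arithmetic subgroup is the covolume, because the integrals of the primitives over horospherical sections tend to zero.

The pairing $\St_v\otimes\St_F\to\RR$ is likewise a relative class, of degree one, and it lifts $\pm s_v$. The cup product of two relative classes is unchanged if either one is replaced by its absolute image. Hence $\langle\ ,\ \rangle\otimes\vol=\pm s_v\otimes\widetilde{\vol}$.

Give the principal congruence subgroup of $\SL_2(\OO_v)$ measure one. It follows that $\Theta(\vol)$ is $\pm s_v$ times the covolume of the principal congruence subgroup of level $v$ in $\SL_2(\OO_F)$. Now $\deg s_v=\pm(q_v-1)$. So \eqref{volclass} and \eqref{borelvol} give
\[
\deg\Theta(y_1\cup\dots\cup y_r)=(q_v-1)\,q_v(q_v^2-1)\,\zeta_F^*(-1)/R_2(F),
\]
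up to sign and a power of $2$.
\end{proof}

We put
\begin{equation}\label{partial}
\partial(F)=\ord\frac{w_1(F)w_2(F)\zeta_F^*(-1)}{|WK_2(F)|\,R_2(F)}=f(F)+\sum_{u\mid p}\ord|\mu(F_u)|,
\end{equation}
where the second equality is \eqref{moore}.

\begin{proposition}\label{gcd}
Let $e_1,\dots,e_r$ be part of a basis of $\bigoplus_{u\mid p}E_{F_u}$. Then $\partial(F)\geq0$, and for all sufficiently large $m$ the values $\Phi_Q(e_1,\dots,e_r;\lambda)$, for varying $Q$ and $\lambda$, generate the ideal $p^{\partial(F)}\bar R$.
\end{proposition}

\begin{proof}
Enlarging $Q$ does not lose any values. So we may assume that $Q$ is large and satisfies Lemma~\ref{cheb}(ii). Fix a basis of $\bar\cE_Q$. We claim that there is $\gamma\in\bar R$ with
\begin{equation}\label{det}
\Phi_Q(x_1,\dots,x_r;\lambda)=\gamma\cdot\det(x_1,\dots,x_r,(\lambda_u)_{u\in Q})\quad\text{for all }x_i\text{ and }\lambda.
\end{equation}

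Extend scalars to the localisation $R'$ of the polynomial ring $\bar R[T_u:u\in Q]$ at $(p)$, and take $\lambda_u=o_u+T_u\ell_u$. The vanishing for $x_1=\lambda_u$ is a quadratic identity, so it persists over $R'$. The $\lambda_u$ are part of a basis of $\bar\cE_Q\otimes R'$. An alternating $r$-form that vanishes whenever an argument is one of them is a multiple of the determinant. So \eqref{det} holds for this $\lambda$, with $\gamma\in R'$.

Fix $u$. By Lemma~\ref{cheb}(ii) we can take $x_1=\ell_u$ and $x_2,\dots,x_r\in\bar\cE_Q$ so that the determinant is a unit of $R'$. Then neither the determinant nor the left side of \eqref{det} involves $T_u$, and so $\gamma$ does not. As $u$ was arbitrary, $\gamma\in\bar R$. Comparing coefficients gives \eqref{det} in general.

Now take $\lambda_u=o_u$, and let the $x_i$ be lifts of the $e_i^0$. By the localisation sequence, the cokernel of $(o_u)\colon\cH_Q\to R^Q$ is the kernel of
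\[
H^2(\OO_\emptyset,R(2))\to H^2(\OO_Q,R(2)).
\]
Since $Q$ is large, Poitou--Tate duality shows that the target injects into the sum of the local groups at $\Sigma\cup Q$. Hence, for large $m$, this kernel is $WK_2(F)\otimes\Z_p$. The $o_u$ vanish on $K_3(F)$, on which the $e_i^0$ are coordinates. So the determinant has valuation $\ord|WK_2(F)|$. By Lemma~\ref{base} we get $\gamma\doteq p^{\partial(F)}$, with $\partial(F)\geq0$, once $m$ exceeds a bound that is independent of $Q$.

Finally, Lemma~\ref{cheb}(i), with $Y$ spanned by the $e_i$, gives a $\lambda$ for which $\det(e_1,\dots,e_r,\lambda)$ is a unit.
\end{proof}

\section{A global construction of local classes}\label{s5}

Let $\Omega$ be a finite extension of $\Q_p$ containing $\mu_p$. Its degree $n$ is even.

\begin{proposition}\label{wild}
There are a multiplicative family $(\theta_N)$ over $\Omega$, with $\theta_N$ of degree $N^2n/2+N$, and a class $\vartheta\in\Ext^{3n/2+1}_{\SL_2(\Omega)}(\St,\Z_p)$ with the following properties.
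\begin{itemize}
\item[(i)] The class $\theta_1$ is the cup product modulo $p$ of $n/2+1$ continuous homomorphisms $\Omega^\times\to\Z_p$ that are independent modulo $p$.
\item[(ii)] The pullback of $\theta_2$ to $\SL_2\times\GL_1$ is a unit multiple of $\vartheta\otimes\theta_1$ modulo $p$.
\item[(iii)] There are $a(\Omega)\in\Q_p$, and a part $e_1,\dots,e_{n/2}$ of a basis of $E_\Omega$, such that $\vartheta=a(\Omega)\,z\cup[e_1]\cup\dots\cup[e_{n/2}]$ after tensoring with $\Q$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mu=\mu_{p^\infty}(\Omega)$. By Krasner's lemma there is an extension $F'$ of $\Q(\mu)$ with a single place $h$ above $p$, and with $F'_h=\Omega$. It is special and has $n/2$ complex places, and $h$ does not split in $F'(\mu_{p^\infty})$. We apply \S\ref{choosing} to $F'$, for a large $m$.

For $A=R(1)$ and large $Q$, the space $V_Q$ is $\Hom((\OO_Q^\times)_\tf,\Fp)$, of dimension $n/2+|Q|$. Cyclotomic characters localise injectively at $h$, and they form a cyclic group. So some free submodule $Y\subset\Hom(\Omega^\times,R)$ of rank $n/2$ satisfies the hypothesis of Lemma~\ref{cheb}(i). By that lemma and Remark~\ref{simult}, we can choose a large $Q$ and $\lambda$ such that
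\begin{itemize}
\item[(a)] a basis of $Y$ and the $\lambda_u$ give a basis of $\Hom((\OO_Q^\times)_\tf,\Fp)$;
\item[(b)] the $\lambda_u$ are independent in the space $V_Q$ for $A=R(2)$.
\end{itemize}
Let $\theta_N$ be the transfer to $h$ of the families of Lemma~\ref{tame} at the places of $S=Q$. It has the stated degree, and the family is multiplicative by Proposition~\ref{levi}.

To prove (i), write $\Omega^\times=\mu\times J$ and $\OO_Q^\times=\mu\times\Lambda_0$, with $\Lambda_0\subset J$. Modulo $p$ the $\lambda_u$ are trivial on $\mu$. So $\theta_1$ is inflated from the transfer for the pair $\Lambda_0\subset J$. The mod $p$ cohomology rings of $\Lambda_0$ and $J$ are exterior algebras on $H^1$, with top degrees $n/2+|Q|$ and $n+1$.

The functor $R\Gamma(J,-)$ takes $\cS(J)$ to $\Fp[-1]$. It takes $[\Lambda_0]$ to the fundamental class of $\Lambda_0$ and, by Lemma~\ref{measure}(i), it takes $\mu_J$ to an isomorphism onto $H^{n+1}(J,\Fp)$. Hence the transfer is bijective in top degree. By \eqref{projection}, $\theta_1$ is then Poincar\'e dual to the image in $H_{n/2}(J,\Fp)$ of the cap product of $\prod\lambda_u$ with the fundamental class of $\Lambda_0$. This image is decomposable, and it is non-zero by (a). This proves (i).

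Next, with coefficients $R$ and with $x$ as in \eqref{isogeny}, put
\[
\vartheta^{(m)}=\sum_xx^*\Theta_{\SL_2}\Bigl(\bigotimes_{u\in Q}\vartheta_u(\lambda_u)\Bigr)\in\Ext^{3n/2+1}_{\SL_2(\Omega)}(\St,R).
\]
It satisfies (ii), by \eqref{isogeny} and Lemma~\ref{tame}.

By \eqref{free} and (b), the quotient of $\cE_Q$ by $\cE_Q[p^{m_1}]$ and the $\lambda_u$ is generated by $n/2$ elements. So the map from $E_\Omega$ to this quotient kills a direct summand $E^{(m)}$ of rank $n/2$. For $e\in E^{(m)}$, Lemma~\ref{chern}(i) shows that $p^{m_1}[e]$ annihilates $\bigotimes\vartheta_u(\lambda_u)$ on $\SL_2(\OO_Q)$. The class $[e]$ is invariant under $\GL_2(\Omega)$. Hence \eqref{projection} gives $p^{m_1}[e]\cup\vartheta^{(m)}=0$.

By compactness, there is a sequence of values of $m$ along which $\vartheta^{(m)}$ converges to a class $\vartheta$, and bases of the $E^{(m)}$ converge to some $e_1,\dots,e_{n/2}$. Then $p^{m_1}[e_i]\cup\vartheta=0$ for all $i$, and (iii) follows from Lemma~\ref{chern}(ii). For $(\theta_N)$ we take the family attached to any one $m$ with $\vartheta^{(m)}\equiv\vartheta\bmod p$.
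\end{proof}

We fix these data once and for all, for each isomorphism class of $\Omega$.

\section{The proof of Theorem \ref{local}}\label{s6}

Let $F$ be special and let $h=v$ be as in \S\ref{detsec}. Put $d=[L:F]$. Then $d<p$, the place $v$ is inert in $L$, and the character $\kappa$ of \S\ref{levisec} has order $d$. For $u\mid p$ we write $(\theta_{u,N})$ and $\vartheta_u$ for the data of Proposition~\ref{wild}.

\subsection{The choice of auxiliary places}\label{choice}
For large $Q$, let $\OO'$ be the integral closure of $\OO_Q$ in $L$. It is a principal ideal domain, and $\OO'=\OO_Q[\zeta]$ for a generator $\zeta$ of $\mu_p$. All places of $S$ split completely in $L$. So, by Dirichlet's theorem, every eigenspace of $\Gal(L/F)$ on $\Hom(\OO'^\times_\tf,\Fp)$ has dimension $r+|S|$. These eigenspaces are the spaces $V_Q$ for the $d$ modules $A=R(1)\otimes\chi$.

Let $Y$ be spanned by the homomorphisms of Proposition~\ref{wild}(i), for all $u\mid p$. Its rank is $r+|S|-|Q|$. Its component at $v$ is zero, whereas non-zero cyclotomic characters are non-zero at $v$. By Lemma~\ref{cheb}(i) and Remark~\ref{simult}, we can choose $Q$ and $\lambda$ so that we get a basis of $V_Q$ for all $d$ characters $\chi$ at once.

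For $u\in Q$, let $(\theta_{u,N})$ be the family that Lemma~\ref{tame} attaches to $\lambda_u$. The choice just made means that
\begin{equation}\label{tau}
\tau=\prod_{u\in S}\ \prod_{\sigma\colon L\to F_u}\sigma^*\theta_{u,1}\quad\text{generates}\quad H^{d(r+|S|)}(\OO'^\times_\tf,\Fp),
\end{equation}
which is the top cohomology group. Here $\sigma$ runs over the $F$-embeddings. We use the notation $\Theta_N^\psi$ of \S\ref{levisec}; these classes have degree $N$.

\subsection{Localisation at an element of order $p$}

\begin{proposition}\label{smith}
For every power $\psi$ of $\kappa\circ\det$, the class $\Theta_d^\psi$ is non-zero.
\end{proposition}

\begin{proof}
Let $G=\GL_d$, and embed $L^\times$ in $G(F)$ by the basis $1,\zeta,\dots,\zeta^{d-1}$. Put $C=\langle\zeta\rangle$. Let $H\subset G_v$ be generated by the principal congruence subgroup, a uniformiser of $F_v$, and the group $\mu'$ of roots of unity of order prime to $p$ in $L_v$. Then $H$ is the product of $\Z$ with a compact group of order prime to $p$. It is normalised by $C$, and
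\begin{equation}\label{torus}
L_v^\times=\mu_{p^t}\times(L_v^\times\cap H),\qquad\mu_{p^t}\subset\Lambda .
\end{equation}
The character $\psi$ is trivial on $HC$.

Put $W=\St_v^H$. Apply $R\Gamma(H,-)$ to $\Theta_d^\psi$, restrict to $W$, and project onto $H^1(H,\Fp)=\Fp$. This gives a class in $\Ext_C^{d-1}(W,\Fp)$. We show that its image in Tate cohomology is non-zero.

\smallskip\noindent\emph{Step 1: reduction to one arithmetic group.}
We have $R\Gamma(H,\cS(G_v))\simeq\Fp[G_v/H][-1]$. The stabilisers of $\Lambda$ on $G_v/H$ have no $p$-torsion, and are virtually products of $\Z$ with $S$-arithmetic groups. So they are duality groups over $\Fp$ of dimension $\nu+1$ with dualising module $\cD$, and $[\Lambda]$ becomes the sum of their fundamental classes. Our class is accordingly a sum over $x\in\Lambda\backslash G_v/HC$. If $\Lambda\cap xHCx^{-1}$ has no $p$-torsion, then the term for $x$ factors through a bounded complex of projective $\Fp[C]$-modules, and so vanishes in Tate cohomology.

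Every subgroup of order $p$ in $HC$ is $H$-conjugate to $C$. If $x\zeta x^{-1}\in\Lambda$, then this element is $\Lambda$-conjugate to $\zeta$, since $\OO_Q[\zeta]$ is a principal ideal domain. Thus $x\in\Lambda L_v^\times=\Lambda(L_v^\times\cap H)$, by \eqref{torus}. So only $x=1$ contributes.

Put $\Gamma=\Lambda\cap H$. The same argument shows that every subgroup of order $p$ in $\Gamma C$ is conjugate to $C$. The normaliser of $C$ is $\Gamma_L\times C$, where $\Gamma_L=\Gamma\cap L^\times$. By \eqref{torus}, $\Gamma_L\cong\OO'^\times_\tf$.

\smallskip\noindent\emph{Step 2: Farrell cohomology.}
Let $\theta=\bigotimes_{u\in S}\theta_{u,d}$. The term for $x=1$ is the image of $\beta=\langle\ ,\ \rangle\otimes\theta$ under
\[
\mathcal{M}:=\widehat{\Ext}{}^*_{\Gamma C}(W\otimes\cD,\Fp)\cong\widehat{\Ext}{}^{*-\nu-1}_C(W,\cC(\Gamma,\Fp))\longrightarrow\widehat{\Ext}{}^{*-\nu-1}_C(W,\Fp).
\]
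Here the first map is duality and the second is the augmentation. By Brown's theorem for groups of $p$-rank one \cite[Cor.~X.7.4]{Br}, restriction from $\Gamma C$ to $\Gamma_L\times C$ is an isomorphism on mod $p$ Farrell cohomology, for any coefficient module. Dually, $\cC(\Gamma_L,\Fp)\to\cC(\Gamma,\Fp)$ is a stable equivalence.

The element $\zeta$ acts irreducibly on $F^d$ and on $k_v^d$. So $C$ acts freely on the proper flags over $F$, and on the $\mu'$-orbits of proper flags over $k_v$. The Solomon--Tits resolutions therefore give stable equivalences $\Fp[1-d]\to\St_F$ and $W\to\Fp[d-1]$. They are adjoint under the pairing, so $W\otimes\St_F\to\Fp$ is a stable equivalence too.

It follows that, up to a shift, $\mathcal{M}\cong H_*(\Gamma_L,\Fp)\otimes\widehat H^*(C,\Fp)$. The ring $H^*(\Gamma_L,\Fp)$ acts by cap product, and the augmentation is the projection to $H_0$. By \eqref{tau}, the augmentation is injective on $\tau\mathcal{M}$. It remains to show that $\beta$ is a non-zero element of $\tau\mathcal{M}$.

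\smallskip\noindent\emph{Step 3: restriction to the torus.}
For $u\in S$ the torus $(L\otimes F_u)^\times$ is split. Apply multiplicativity $d-1$ times. The restriction of $\theta_{u,d}$ to this torus is then a unit multiple of $\prod_\sigma\sigma^*\theta_{u,1}$, tensored with the measures of $d-1$ vector groups. The eigenvalues of $\zeta$ are distinct, so $C$ has no non-zero fixed vectors in these groups. By Lemma~\ref{measure}(iii), their measures are stable equivalences.

Hence $\beta$ restricts on $\Gamma_L\times C$ to $\tau\cup\eta$, where $\eta\colon W\otimes\cD\to\Fp[j]$ is a stable equivalence for $C$. Since $\Gamma_L$ has finite cohomological dimension, cup product with $\eta$ is an isomorphism from $\widehat H^*(\Gamma_L\times C,\Fp)$ onto $\mathcal{M}$. Thus $\beta=\tau\eta\ne0$.
\end{proof}

\subsection{From $\GL_d$ to $\GL_2$}

\begin{proposition}\label{two}
The class $\Theta_2$ is non-zero.
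\end{proposition}

\begin{proof}
For $d=2$ this is Proposition~\ref{smith}. For $d=1$ that proposition gives $\Theta_1\ne0$, and we apply Proposition~\ref{levi} with $a=b=1$.

Suppose that $d\geq3$. Let $P\subset G=\GL_d$ have type $(2,d-2)$, and let $\psi=\kappa^{-2}\circ\det$. We claim that
\begin{equation}\label{inj}
\Ext^d_{G_v}(\St_v,\psi^{-1})\to\Ext^d_{G_v}(\Ind_P^G\St_{M,v},\psi^{-1})\quad\text{is injective.}
\end{equation}

The Solomon--Tits resolution of $\St_v$ has a term $\Ind_{P'}^G\Fp$ for each standard parabolic $P'=M'U'$, placed in homological degree equal to the semisimple rank of $M'$. The terms with $P'\subset P$ resolve $\Ind_P^G\St_{M,v}$. So it suffices to show that the other terms contribute nothing to $\Ext^d$. The term $P'=G$ contributes $H^1(G_v,\psi^{-1})$. This vanishes, since $\psi\ne1$ and $\SL_d(F_v)$ is perfect.

Let $P'\ne G$ have blocks of sizes $n_1,\dots,n_k$. By \eqref{frob} it contributes through $H^*(M'_v,\psi^{-1}\delta_{P'})$. For $j<d$ the parahoric subgroups of $\SL_j(F_v)$ have order prime to $p$. The action on the building then shows that $\SL_j(F_v)$ is $\Fp$-acyclic. So the contribution vanishes unless $\delta_{P'}=\psi$ on $M'_v$.

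Write $\delta_{P'}=\prod_i\kappa(\det_i)^{b_i}$. Then $b_i-b_{i+1}=n_i+n_{i+1}$ and $b_k=n_k-d$. The equality $\delta_{P'}=\psi$ requires $b_i\equiv-2\bmod d$ for all $i$. This forces $k=2$ and $n_1=2$, that is, $P'=P$. This proves \eqref{inj}.

By Proposition~\ref{smith}, \eqref{inj} and the remark following \eqref{frob}, the restriction of $\Theta_d^\psi$ to $\bar P_v$ is non-zero. By Proposition~\ref{levi} it is a unit multiple of $\mu_{\bar U_v}\otimes\Theta_2\otimes\Theta_{d-2}$. So $\Theta_2\ne0$.
\end{proof}

\subsection{Completion of the proof}
For arbitrary $Q$ and $\lambda$, consider the transfer for $\SL_2$ with coefficients $R$,
\[
\epsilon(\lambda)=\Theta\Bigl(\bigotimes_{u\mid p}\vartheta_u\otimes\bigotimes_{u\in Q}\vartheta_u(\lambda_u)\Bigr)\in\Ext^1_{\SL_2(F_v)}(\St_v,R).
\]
Take $Q$ and $\lambda$ as in \S\ref{choice}. By \eqref{isogeny}, Lemma~\ref{tame} and Proposition~\ref{wild}(ii), the pullback of $\Theta_2$ to $G'_v$ is a unit multiple of $\epsilon'\otimes\Theta_1$, where $\epsilon'=\sum_xx^*\epsilon(\lambda)\bmod p$. By Proposition~\ref{two}, the class $\epsilon'$ is non-zero and invariant under $\GL_2(F_v)$.

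As in \S\ref{detsec}, $\epsilon'$ comes from a pair in $\Fp^2$. The group $\GL_2(F_v)$ exchanges the two types of vertex, so by averaging we may take this pair to be $(b,b)$, with $b\ne0$. Thus $\deg\epsilon'\neq0$, and $\deg\epsilon(\lambda)$ is a unit. Hence, for every large $m$, the values $\deg\epsilon(\lambda)$ generate $\bar R$ as $Q$ and $\lambda$ vary.

Now let $e_1,\dots,e_r$ be the elements of Proposition~\ref{wild}(iii), for all $u\mid p$ together, and put $a=\prod_{u\mid p}a(F_u)$. That proposition gives an integer $j$, independent of $m$, $Q$ and $\lambda$, such that $p^ja\in\Z_p$ and
\[
p^j\deg\epsilon(\lambda)=\pm(p^ja)\,\Phi_Q(e_1,\dots,e_r;\lambda).
\]
By Proposition~\ref{gcd} we get $p^j\bar R=(p^ja)\,p^{\partial(F)}\bar R$ for all large $m$. So $a\ne0$ and $\partial(F)=-\ord a$. By \eqref{partial},
\[
f(F)=\sum_{u\mid p}\bigl(-\ord a(F_u)-\ord|\mu(F_u)|\bigr).
\]
Each summand depends only on $F_u$. This proves Theorem~\ref{local}, and with it Theorem~\ref{main} and Corollary~\ref{geo}.\qed

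\appendix
\section{Measures on $p$-adic manifolds}\label{app}

We prove Lemma~\ref{measure}. Part (i) belongs to the duality theory of Lazard \cite{La} and Kohlhaase \cite{Ko}. Put $n=n_Z$.

\begin{proof}[Proof of \textup{(i)}]
Let $H\subset J$ be a small uniform open subgroup. It and its closed subgroups are then orientable Poincar\'e duality groups over $R$. The module $\cS(Z)$ is a direct sum over the $H$-orbits. Duality and Shapiro's lemma give
\[
\Ext^i_H(\cS(Hz),R)=H^i(H,R[[H/H_z]])\cong H_{\dim J-i}(H_z,R).
\]
This vanishes for $i<n$ and is free of rank one for $i=n$. Shrinking $H$ induces the group-theoretic transfer, which is bijective on top homology.

Hence $\varinjlim_H\Ext^i_H(\cS(Z),R)$ vanishes for $i<n$. For $i=n$ it is smoothly induced from a character of $J_z$, namely the quotient of the duality characters of $J$ and $J_z$. This character is trivial if $J_z$ is perfect. Modulo $p$, a duality character is $g\mapsto\det\mathrm{Ad}(g)\,|\det\mathrm{Ad}(g)|_p$, up to inversion \cite[\S5]{Ko}. So it is also trivial under the second hypothesis.

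These limits are the derived functors of smooth $\Hom$. Thus $\Ext^n_J(\cS(Z),R)$ is the module of $J$-invariants of the first non-vanishing one, and it is free of rank one. The description of $\mu_Z(1_{Hz})$ follows from the displayed isomorphism.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
We may take $H=\exp\mathfrak{l}$, where $\mathfrak{l}$ is a small multiple of any given lattice in the Lie algebra. Then $H^*(H,\Fp)=\bigwedge^*(\mathfrak{l}/p)^\vee$. Let $\mathfrak{t}$ be the image of $\mathfrak{l}$ in the tangent space at $z$. By (i), the class $\mu_Z(1_{Hz})$ spans the line $\bigwedge^n(\mathfrak{t}/p)^\vee$.

For a pullback, choose compatible lattices for $J'$ and $J$ with the same image $\mathfrak{t}$. For a product, choose $\mathfrak{l}$ so that $\mathfrak{t}$ is a product of lattices. In both cases the new class takes a non-zero value on the indicator function of the orbit, so it is a measure.
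\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Let $Z_0$ be a $C$-stable lattice in $Z$. The module $\cS(Z\setminus\{0\})$ is free over $\Fp[C]$. So $1\mapsto1_{Z_0}$ is a stable equivalence $\Fp\to\cS(Z)$. This settles the case $u\nmid p$.

For $u\mid p$, write $Z_0=Z_1\otimes\Z_p$, where $Z_1$ is a free $\Z[\zeta]$-module, and let $Z_\RR=Z_1\otimes\RR$. Then
\[
\Ext^n_{Z_0\rtimes C}(\cS(Z_0),\Fp)=H^n(Z_1\rtimes C,\Fp[[Z_0]]).
\]
This group is generated by the image of the equivariant Thom class in
\[
H^n(Z_1\rtimes C,\Fp[Z_1])=H^n_{c,C}(Z_\RR,\Fp).
\]
So the restriction of $\mu_Z(1_{Z_0})$ to $C$ is a unit multiple of the Euler class of $Z_\RR$. Since $Z_\RR$ has no non-zero fixed vectors, this Euler class is invertible in $\widehat H^*(C,\Fp)$.
\end{proof}

\end{document}
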